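\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\mL}{\mathsf{mL}}
\newcommand{\mD}{\mathsf{mD}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Strong Inapproximability of Monotone Formula Size\\ from Truth Tables}
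\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for some constant $\delta>0$, the following tasks are $\NP$-hard under randomised quasipolynomial-time reductions. In both, the input is the full truth table, of length $N=2^n$, of a monotone Boolean function.
\begin{enumerate}
\item Approximating its monotone formula size within a factor of $N^{\delta}$.
\item Approximating its monotone depth within an additive error of $\delta n$.
\end{enumerate}
To our knowledge, this is the first worst-case hardness result with a factor polynomial in the length of the truth table for any standard model of Boolean formulas or circuits without oracle gates. The proof combines a succinct PCP with multiplicative secret sharing from algebraic curves, in order to embed a hard graph into a monotone function with very few variables.
\end{abstract}

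\section{Introduction}

\paragraph{Meta-Complexity}
How well can the complexity of a Boolean function be estimated from its truth table? Under cryptographic assumptions, hardly at all~\cite{RR97,KC00}. Much less is known under worst-case assumptions. Following Cavalar, de Rezende, Gray and Santhanam~\cite{CRGS26}, call an inapproximability result \emph{strong} if it excludes a factor $N^{\Omega(1)}$, where $N$ is the length of the input. One reason to seek such factors is a theorem of Hirahara~\cite{Hir18}: if approximating general circuit size within $N^{1-\epsilon}$ were $\NP$-hard for every $\epsilon>0$, then worst-case hardness of $\NP$ would imply average-case hardness.

The factors known for truth tables are far smaller. They are at most logarithmic in $N$ for DNFs~\cite{AHMPS08,KS08}, constant for bounded-depth formulas~\cite{Ila20}, and a small power of $\log N$ for circuits computing partial functions~\cite{Hir22}. Exact formula minimisation is hard under ETH~\cite{Ila21}, and circuit minimisation is $\NP$-hard under a combination of cryptographic and complexity-theoretic assumptions~\cite{HI25}. The strong result of Huang, Ilango and Ren~\cite{HIR23} concerns circuits with an oracle supplied in the input.

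\paragraph{Monotone Complexity and Learning}
Cavalar et al.~\cite{CRGS26} use lifting theorems to obtain strong inapproximability for monotone formulas and circuits under the randomised Exponential-Time Hypothesis (rETH). Their input is a list of labelled examples, as is natural in learning. They point to the truth-table problem, and to new techniques for strong inapproximability, as important goals.

Passing from a list to a truth table raises two difficulties. First, only $n=\log N$ variables are available, so a strong gap requires a lower bound of the form $2^{\Omega(n)}$. Such bounds are known for explicit functions in the case of monotone formulas~\cite{PR17}, but here the bound has to depend on the unsatisfiability of an instance much larger than $n$. Second, the reduction has to specify the function everywhere, and it does not know the satisfying assignment from which the small formula is built.

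\subsection{Our Results}

We overcome both difficulties for formulas.

\begin{theorem}[Informal]\label{thm:intro}
There is $\delta>0$ such that approximating the monotone formula size of a total monotone function within a factor $N^{\delta}$, given its truth table of length $N$, is $\NP$-hard under randomised quasipolynomial-time many-one reductions.
\end{theorem}

Theorem~\ref{thm:main} gives the formal statement. Every monotone function has a monotone formula of size at most $N\log N$, so only the value of $\delta$ can be improved in the factor. The same reduction applies to depth and to learning (Corollary~\ref{cor:main}).

\begin{theorem}[Informal]
There are $\delta,\eta>0$ such that, unless $\NP$ has randomised quasipolynomial-time algorithms, no quasipolynomial-time algorithm can
\begin{enumerate}
\item approximate monotone depth within additive error $\delta n$ from the truth table, or
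\item learn monotone formulas of size $s$ on $O(\log s)$ variables by monotone formulas of size $s^{1+\eta}$, even under the uniform distribution and with membership queries.
\end{enumerate}
\end{theorem}

Compared with the inapproximability of formula size in~\cite{CRGS26}, Theorem~\ref{thm:intro} holds for total functions and under a weaker assumption. Under rETH it gives a time lower bound of $\exp(\exp((\log N)^{\Omega(1)}))$, where their bound is $N^{\Omega(\log N)}$. On the other hand, their result has exponent $1-\epsilon$ and also covers circuits. Our $\delta$ is a small constant, and our proof uses the tree structure of formulas. We do not prove strong inapproximability of monotone \emph{circuit} size from truth tables.

\subsection{Technical Overview}

\paragraph{Overall approach}
From a 3-CNF formula $\varphi$ we build a graph whose vertices we call \emph{words}. If $\varphi$ is satisfiable, the non-adjacent pairs of words are a union of few rectangles. Otherwise, every fairly large set of words spans many edges. To each word $a$ we attach a monotone function $F_a$, and we put
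\[
h_b=\bigvee_{a\not\sim b}F_a .
\]
This definition does not refer to a satisfying assignment. Still, if one exists, then all the functions $h_b$ are disjunctions of a few common subformulas, one for each rectangle. The reduction outputs, in essence, $f(w,u)=h_{r(w)}(u)$, where $r$ consists of random tables with $M$ entries each. In the satisfiable case a formula for $f$ needs only a few copies of the tables.

In the unsatisfiable case it needs many. We define when a monotone function is \emph{critical} for a word $b$, so that $h_b$ has no small formula over non-critical functions. The main lemma says that \emph{every} monotone function is critical for only a tiny fraction of the words. A subformula that is too small to store the tables is therefore rarely critical for $r(w)$. So a formula for $f$ must have many parts, each nearly as large as a table. Charging each part for the information that it holds is in the spirit of Nechiporuk's method~\cite{Nec66}.

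\paragraph{The functions $F_a$}
We express adjacency of $a$ and $b$ as solvability of constantly many equations over a field of size $2^{\Theta(n)}$. This is possible because our PCP has an adjacency circuit of polylogarithmic size. Each unknown is hidden as an inner product of a vector held by Alice, who has $a$, and a vector held by Bob, who has $b$. Multiplicative secret sharing from curves~\cite{CC88,CC06} turns each equation into $O(n)$ checks over a constant alphabet. The monotone variables list the possible values of Alice's side of each check, and $F_a$ accepts the inputs that contain one of her encodings of $a$.

\paragraph{Few critical words}
When $a=b$, the equations have no solution. We define a signed measure on pairs of inputs that behaves as if they had one, and call $g$ critical if it separates a rectangle of noticeable measure. Suppose that $g$ is critical for many words. A second-moment argument then finds adjacent words $a,b$ for which the measure is noticeable on pairs made of an $a$-input accepted by $g$ and a $b$-input rejected by $g$. For these words the equations do have a solution, and rectangles cannot tell the signed measure from true solutions. This yields an accepted input below a rejected one, which contradicts monotonicity.

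\section{Preliminaries}

\subsection{Basic Complexity}

Monotone formulas use $\wedge$ and $\vee$ gates of fan-in two. The size of a formula is its number of leaves, and constant functions have size $0$. We write $\mL(f)$ and $\mD(f)$ for the minimum size and depth of a monotone formula for $f$, so $\mL(f)\le2^{\mD(f)}$. Logarithms are binary, and quasipolynomial in $m$ means $2^{\polylog(m)}$. The hypothesis rETH states that randomised algorithms for 3SAT need time exponential in the number of variables.

We use the Karchmer--Wigderson game in the following form. It is proved by walking down from the root, splitting rows at $\vee$ gates and columns at $\wedge$ gates.

\begin{lemma}[\cite{KW90}]\label{lem:kw}
Suppose $h$ is computed by a monotone formula whose leaves are labelled by functions $g_1,\dots,g_p$. Then $h^{-1}(1)\times h^{-1}(0)$ has a partition into $p$ possibly empty rectangles, the $i$th of which lies in $g_i^{-1}(1)\times g_i^{-1}(0)$.
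\end{lemma}

The next lemma is a standard tree decomposition.

\begin{lemma}\label{lem:cut}
For $s_0\ge2$, every monotone $f$ has a monotone formula with $O(1+\mL(f)/s_0)$ leaves, each labelled by a monotone function $g$ with $\mL(g)\le s_0$.
\end{lemma}

\begin{proof}
Take a formula of size $s=\mL(f)$, and call a node heavy if it has more than $s_0/2$ leaves below it. There are $O(s/s_0)$ heavy nodes with zero or two heavy children. The other heavy nodes form $O(s/s_0)$ paths, and each has one light child. Cut each path into segments whose light children have total size at most $s_0$, and more than $s_0/2$ except for one segment per path. A segment applies to the value $z$ entering from below the map $z\mapsto g_0\vee(g_1\wedge z)$, where $g_c$ is obtained by setting $z=c$. Replace each segment by this expression.
\end{proof}

\subsection{Bilinear Forms}

Throughout, $q=2^{12}$, $\F=\F_q$, and $\chi:\F\to\{\pm1\}$ is a nontrivial additive character. If $\psi$ is an $\F$-bilinear form of rank $\rho$ and $x,y$ are independent and uniform, then $\E\chi(\psi(x,y))=q^{-\rho}>0$. Lindsey's lemma (see~\cite{CG88}) states that, for functions $p,p'$ with values in $[-1,1]$,
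\begin{equation}\label{eq:lindsey}
\bigl|\E\,p(x)p'(y)\chi(\psi(x,y))\bigr|\le q^{-\rho/2}.
\end{equation}
The same holds with $\F_2$ in place of $\F$ and $2$ in place of $q$.

\subsection{Succinct Hard Graphs}

Graphs are undirected and have no loops, so every pair $(v,v)$ is non-adjacent. We need hardness of covering the non-adjacent pairs by rectangles, for graphs whose adjacency relation has very small circuits. The following theorem is assembled from known PCP techniques in Appendix~\ref{app:graphs}.

\begin{theorem}\label{thm:graphs}
There is an absolute constant $c$ such that, for every fixed $t\ge2$, a deterministic quasipolynomial-time algorithm does the following. Given a 3-CNF formula $\varphi$ of sufficiently large size $m$, it outputs a graph on a nonempty set $\Gamma\subseteq\{0,1\}^B$ and a circuit of size $S$ deciding adjacency on $\Gamma\times\Gamma$, where $\log m\le B\le S\le\polylog(m)$. Moreover:
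\begin{enumerate}
\item If $\varphi$ is satisfiable, the set of non-adjacent ordered pairs is a union of at most $2^{cB/t^2}$ rectangles.
\item If $\varphi$ is unsatisfiable, every independent set has size at most $2^{-B/(ct)}|\Gamma|$.
\end{enumerate}
\end{theorem}

\section{Embedding a Graph into Few Monotone Variables}

\paragraph{Parameters}
Let $\ell$ be a sufficiently large constant power of two, and put $t=\ell^2$ and $D=\ell^4$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ do not depend on $\ell$ unless we write $O_\ell(\cdot)$, and $m$ is always large in terms of $\ell$. Apply Theorem~\ref{thm:graphs} to $\varphi$.

Choose $j$ with $3S\le j=O(S)$ such that $k=(2j-1)(2j)(2j+1)$ lies in $[2\cdot64^i,4\cdot64^i]$ for some integer $i$. This is possible because consecutive values of the product have ratio less than $2$. Let $\K$ be the extension of $\F$ of degree $k$, and let
\[
Q=|\K|=q^k .
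\]
Let $\K_1,\K_2,\K_3$ be the subfields of degrees $2j-1$, $2j$ and $2j+1$, each with a fixed $\F$-basis. The degrees are pairwise coprime, so multiplication identifies $\K_1\otimes\K_2\otimes\K_3$ with $\K$. We write $\Tr_i$ for the trace from $\K$ to $\K_i$.

\subsection{The Graph on Words}

The \emph{symbols} of $z\in\K$ are the elements $\Tr_1(z\beta\gamma)\in\K_1$, where $\beta$ and $\gamma$ range over the bases of $\K_2$ and $\K_3$. Every list of symbols comes from exactly one $z$. We use the $2j-1$ coordinates of a symbol to store bits: a $B$-bit \emph{tag}, followed by as many $B$-bit \emph{slots} as fit, followed by zeros.

A \emph{word} is a tuple $a=(a_1,\dots,a_D)\in\K^D$ in which every symbol of $a_d$ has tag $d$ and every slot holds a vertex of $\Gamma$. The set of words is a product $\Omega=\Omega_1\times\dots\times\Omega_D$ with $\Omega_d\subseteq\K$. It is in bijection with $\Gamma^R$, where the number $R$ of slots satisfies $Dk/2\le RB\le Dk$. Two words are \emph{adjacent}, written $a\sim b$, if there is a slot in which they hold adjacent vertices.

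\begin{lemma}\label{lem:words}
There is $\epsilon=Q^{-\Omega(\ell^2)}$ such that the following hold.
\begin{enumerate}
\item If $\varphi$ is satisfiable, then $\{(a,b):a\not\sim b\}$ is a union of $Q^{O(1)}$ rectangles $A\times A'$, where each of $A$ and $A'$ is a product of subsets of the $\Omega_d$.
\item If $\varphi$ is unsatisfiable, every $T\subseteq\Omega$ with $|T|>\epsilon|\Omega|$ contains at least $|T|^2/Q$ adjacent ordered pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, choose one rectangle from Theorem~\ref{thm:graphs} in each slot. This gives at most $2^{cRB/t^2}\le2^{ck}$ rectangles.

For the second, let $\epsilon=2\cdot2^{-RB/(ct)}$. Call a vertex popular in a slot if at least a $1/(2R2^B)$ fraction of $T$ holds it there. At least half of the words in $T$ hold only popular vertices. If the popular vertices of every slot were independent, we would have $|T|\le\epsilon|\Omega|$. So some slot has two adjacent popular vertices, which gives at least $|T|^2/(2R2^B)^2$ pairs. Finally, $(2R2^B)^2\le Q$ because $B=O(k^{1/3})$.
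\end{proof}

\subsection{Equations for Adjacency}

Call an equation over $\K$ \emph{elementary} if it has one of the forms $x+y=z$, $xy=z$, $x^{q^i}=y$ or $x=\theta$, where $\theta$ is a constant. Call a relation \emph{simple} if it is a projection of the solution set of $O(1)$ elementary equations.

We say that $z,z'\in\K$ \emph{clash} if, for some $\beta,\gamma$, their symbols at $(\beta,\gamma)$ consist of bits, have the same nonzero tag, and hold in some slot a pair accepted by the adjacency circuit.

\begin{lemma}\label{lem:clash}
Clashing is a simple relation.
\end{lemma}

\begin{proof}
Membership in $\K_i$ is the equation $x^{|\K_i|}=x$. Fix $\theta$ with $\Tr_i(\theta)=1$. Then $\Tr_i(x)=y$ if and only if $y\in\K_i$ and $x-\theta y=\omega^{|\K_i|}-\omega$ for some $\omega\in\K$. So the graphs of the traces are simple.

Every $\F$-linear map from $\K_1\K_2$ to $\K_3$ extends to a $\K_3$-linear functional on $\K$, and therefore has the form $x\mapsto\Tr_3(\theta x)$ for some $\theta$. The same is true after permuting the indices. Hence every linear map between two different $\K_i$ has a simple graph. So does every bilinear map $\K_1\times\K_2\to\K_3$, since it factors through the product.

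Now consider $O(j)$ quadratic equations over $\F$ in the coordinates of $O(1)$ elements of the three subfields. With $O(1)$ linear maps we can copy all the coordinates into $O(1)$ elements of $\K_1$, and also into $O(1)$ elements of $\K_2$. Each group of $2j+1$ equations then says that a sum of $O(1)$ bilinear, linear and constant terms vanishes in $\K_3$. So the system defines a simple relation. In particular, this covers acceptance by a nondeterministic Boolean circuit of size $O(j)$, whose gate values we keep in $O(1)$ further elements.

To express clashing, quantify over $\beta\in\K_2$ and $\gamma\in\K_3$, and form $\Tr_1(z\beta\gamma)$ and $\Tr_1(z'\beta\gamma)$. A circuit of size $O(j)+S=O(j)$ checks that $\beta$ and $\gamma$ are basis vectors, checks the tags, guesses a slot and tests adjacency.
\end{proof}

We now define a system $\cE$ of $O(D)$ equations in unknowns $\xi_v\in\K$, with two words $a,b$ as parameters. Take two complete binary trees with $D$ leaves each, and one unknown for every node. There are also an unknown $\xi_0$ and $O(1)$ auxiliary unknowns.
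\begin{itemize}
\item The \emph{unit equation} $e_0$ is $\xi_0=1$.
\item The \emph{root equations} are those of Lemma~\ref{lem:clash} for the unknowns at the two roots, with each equation $x=\theta$ replaced by $x=\theta\xi_0$.
\item Each node $v$ with children $v',v''$ has the equation $(\xi_v-\xi_{v'})(\xi_v-\xi_{v''})=0$.
\item The $d$th leaf $v$ of the first tree has the \emph{$a$-equation} $\xi_v(\xi_v-a_d)=0$. The $d$th leaf $v$ of the second tree has the \emph{$b$-equation} $\xi_v(\xi_v-b_d)=0$.
\end{itemize}

\begin{lemma}\label{lem:system}
For all words $a,b$:
\begin{enumerate}
\item The assignment $\xi=0$ satisfies every equation except $e_0$.
\item If $\cE$ has a solution, then $a\sim b$.
\item If $a\sim b$, then $\cE$ has a solution with $O(\log D)$ nonzero unknowns, and these occur in $O(\log D)$ equations in total.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item is immediate. In a solution, the values at the roots clash, so they are nonzero. Following them down the trees shows that they equal some $a_d$ and some $b_{d'}$. The tags force $d=d'$, and so $a\sim b$. Conversely, if $a_d$ and $b_d$ clash, place these values along the paths to the $d$th leaves, put $0$ on the other nodes, and solve the unit and root equations.
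\end{proof}

\subsection{Checking an Equation Locally}

Let $\nu=11k$. Vectors in $\F^\nu$ are multiplied coordinatewise, and the product of two subspaces is the span of the products of their elements. The next lemma is proved in Appendix~\ref{app:codes}.

\begin{lemma}\label{lem:codes}
There are subspaces $\cN\subseteq\cW$ and $\cP,\cH$ of $\F^\nu$, and a linear map $\pi:\F^\nu\to\K$, with the following properties.
\begin{enumerate}
\item $\pi(\cN)=\K$, $\cN\cN\subseteq\cW$, and $\pi(xy)=\pi(x)\pi(y)$ for all $x\in\cW$ and $y\in\cN$.
\item $\pi(\cP\cH)=0$ and $\dim\cP\ge k/2$.
\item Call a functional $\lambda:\F^\nu\to\F$ \emph{degenerate} if $\lambda(x\cH)=0$ for some nonzero $x\in\cP$. Call it \emph{blind} if there are subspaces $\cW'\subseteq\cW$ and $\cN'\subseteq\cN$ with
\[
\pi(\cW')=\pi(\cN')=\K\qquad\text{and}\qquad\lambda(\cW'\cN)=\lambda(\cW\cN')=0 .
\]
Every degenerate functional is the sum of a blind functional and one of the form $\mu\circ\pi$, with $\mu:\K\to\F$ linear.
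\end{enumerate}
Such objects can be found by exhaustive search in time $2^{O(k^2)}$.
\end{lemma}

For each unknown, Alice holds $X_v\in\K^\ell$ and Bob holds $Y_v\in\K^\ell$, and we set $\xi_v=\langle X_v,Y_v\rangle$. Raising to the power $q^i$ commutes with inner products, and a product of two inner products is an inner product of tensor products. So each equation $e$ can be written as
\[
\langle\alpha_e,\beta_e\rangle=0,\qquad\alpha_e,\beta_e\in\K^L,\qquad L=O(\ell^2),
\]
where one vector is a function of $(a,X)$ and the other is a function of $(b,Y)$. In the $b$-equations we let $\alpha_e$ be Bob's vector. In all other equations it is Alice's. We can then take $\beta_e$ to be independent of $a$ and $b$. By adding a coordinate, we also arrange that $\alpha_e$ starts with $0$ and $\beta_e$ starts with $1$.

An \emph{encoding} of $\alpha_e$ is a tuple $(\hat\alpha,\omega)\in\cW^L\times\cP^\ell$ with $\pi(\hat\alpha_i)=\alpha_{e,i}$ for all $i$. An encoding of $\beta_e$ is a tuple $(\hat\beta,\omega')\in\cN^L\times\cH^\ell$ with $\pi(\hat\beta_i)=\beta_{e,i}$ for all $i$. We call $\omega$ and $\omega'$ the \emph{pads}. A pair of encodings determines the vector
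\[
\zeta_e=\sum_{i\le L}\hat\alpha_i\hat\beta_i+\sum_{i\le\ell}\omega_i\omega'_i\in\F^\nu ,
\]
and $\pi(\zeta_e)=\langle\alpha_e,\beta_e\rangle$. Thus $\zeta_e=0$ implies that $e$ holds. There is an exact converse.

\begin{lemma}\label{lem:exact}
Fix an encoding of $\beta$, where $\beta_1=1$. If $\langle\alpha,\beta\rangle=0$, the fraction of encodings of $\alpha$ that give $\zeta=0$ is at least $Q^{-11}$ and does not depend on $\alpha$.
\end{lemma}

\begin{proof}
For $i\ge2$ choose $z_i\in\cN$ with $\pi(z_i)=\alpha_i$. Put $\hat\alpha_i=z_i\hat\beta_1$ for $i\ge2$, put $\hat\alpha_1=-\sum_{i\ge2}z_i\hat\beta_i$, and put $\omega=0$. This encodes $\alpha$ and gives $\zeta=0$. The set of all such encodings is therefore a coset of the corresponding space for $\alpha=0$. That space has codimension at most $\nu$ among the encodings of $0$.
\end{proof}

\subsection{The Functions \texorpdfstring{$h_b$}{h\_b}}

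Let $\cX_a$ be the set of Alice's \emph{inputs} for the word $a$. An input $x$ consists of all the vectors $X_v$ and, for each equation $e$, an encoding $x_e$ of her vector in $e$. Define Bob's set $\cY_b$ in the same way. The number of encodings does not depend on the vector encoded. So a uniform input is obtained by choosing the $X_v$ uniformly, and then the encodings uniformly and independently. A pair $(x,y)$ is \emph{compatible} if $\zeta_e=0$ for every $e$.

For $i\in[\nu]$, let $x_e(i)\in\F^{L+\ell}$ list the $i$th coordinates of the vectors in $x_e$, and define $y_e(i)$ likewise. We introduce one Boolean variable for each triple $(e,i,z)\in\cE\times[\nu]\times\F^{L+\ell}$. There are $O_\ell(k)$ variables. Identifying assignments with sets, put
\[
u(x)=\{(e,i,z):z=x_e(i)\},\qquad v(y)=\{(e,i,z):\langle z,y_e(i)\rangle=0\}.
\]
Then $u(x)\subseteq v(y)$ if and only if $(x,y)$ is compatible.

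\begin{definition}
For $A\subseteq\Omega$, let $F_A$ be the monotone function that accepts a set if and only if it contains $u(x)$ for some $a\in A$ and $x\in\cX_a$. For a word $b$, let $h_b=F_{\{a\,:\,a\not\sim b\}}$.
\end{definition}

Since $b\not\sim b$, the function $h_b$ accepts $u(x)$ for every $x\in\cX_b$. By Lemma~\ref{lem:system}, it rejects $v(y)$ for every $y\in\cY_b$.

\begin{lemma}\label{lem:upper}
If $A=A_1\times\dots\times A_D$, then $\mD(F_A)=O(\ell^2k)$.
\end{lemma}

\begin{proof}
Once Alice's vector in an equation $e$ is fixed, the presence of one of its encodings is a DNF with $Q^{O(\ell^2)}$ terms of width $\nu$. This has depth $O(\ell^2k)$. Call it the test for $e$.

For each tree node $v$ and each value of $X_v$, we build a formula stating that the choices below $v$ can be made so that all tests in the subtree pass. At a leaf of the first tree, it is a disjunction of tests over $a_d\in A_d$. At a leaf of the second tree, it is a single test. At an inner node, it is a disjunction over $X_{v'}$ and $X_{v''}$ of the conjunction of the test for $v$ with the two formulas below. Each of the $\log D\le\ell$ levels adds $O(\ell k)$ to the depth.

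Finally, $F_A$ is a disjunction, over the $O(1)$ vectors $X_v$ occurring in the unit and root equations, of the conjunction of the tests for these equations with the formulas for the two roots.
\end{proof}

\section{Critical Words}

\subsection{A Signed Measure}

Let $\mathcal{D}_{a,b}$ be the uniform distribution on the pairs $(x,y)\in\cX_a\times\cY_b$ for which $\xi=0$ and $\zeta_e=0$ for all $e\ne e_0$. Such pairs exist by Lemmas~\ref{lem:system} and~\ref{lem:exact}. Let $Z$ consist of all of $(x,y)$ except Alice's encodings for the $a$-equations and Bob's encodings for the $b$-equations.

\begin{lemma}\label{lem:common}
Under $\mathcal{D}_{a,b}$, the law of $Z$ does not depend on $a$ or $b$. Given $Z$, the inputs $x$ and $y$ are independent, the law of $x$ depends only on $(a,Z)$, and the law of $y$ depends only on $(b,Z)$.
\end{lemma}

\begin{proof}
The constraints within $Z$ do not mention $a$ or $b$. Given $Z$, each omitted encoding is constrained only by its own equation. By Lemma~\ref{lem:exact}, its number of valid choices is the same for all $a$ and $b$.
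\end{proof}

Since $\pi(\cP\cH)=0$, the degenerate functionals form a union of cosets of the space $\{\mu\circ\pi\}$, which has $Q$ elements. Let $\Lambda$ contain one blind representative of each of these cosets, with $0\in\Lambda$. Then $|\Lambda|\le Q^{10}$. Define
\[
\kappa(\zeta)=Q^{-10}\sum_{\lambda\in\Lambda}\chi(\lambda(\zeta))\in[-1,1].
\]
Expanding $\one[\zeta=0]$ in characters and summing over each degenerate coset gives
\begin{equation}\label{eq:kernel}
\one[\zeta=0]=\one[\pi(\zeta)=0]\,\kappa(\zeta)+q^{-\nu}\sum_{\lambda\text{ not degenerate}}\chi(\lambda(\zeta)).
\end{equation}
Our signed measure is $\mathcal{D}_{a,b}$ weighted by $\kappa_0=\kappa(\zeta_{e_0})$.

For $\lambda\in\Lambda$, fix subspaces $\cW',\cN'$ witnessing that it is blind. The \emph{$\lambda$-sketch} of an encoding consists of its pad and the residues of its other entries modulo $\cW'$ or $\cN'$, as appropriate. We use two facts.
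\begin{itemize}
\item The value $\lambda(\zeta_e)$ is a bilinear form in the two sketches.
\item The sketch of a uniform encoding is uniform, whatever vector is encoded. This holds because $\cW=\cW'+(\cW\cap\ker\pi)$, and likewise for $\cN$.
\end{itemize}
Under $\mathcal{D}_{a,b}$, the two encodings for $e_0$ are uniform and independent given everything else. So each $\lambda\in\Lambda$ has $\E\chi(\lambda(\zeta_{e_0}))>0$, and the term $\lambda=0$ gives
\begin{equation}\label{eq:mass}
\E_{\mathcal{D}_{a,b}}[\kappa_0]\ge Q^{-10}.
\end{equation}

The next lemma says that, for adjacent words, the signed measure is negligible on rectangles that have no compatible pair.

\begin{lemma}\label{lem:switch}
Let $a\sim b$. Let $p:\cX_a\to[-1,1]$ and $p':\cY_b\to[-1,1]$ satisfy $p(x)p'(y)=0$ for all compatible pairs. Then
\[
\Bigl|\E_{\mathcal{D}_{a,b}}\bigl[p(x)p'(y)\kappa_0\bigr]\Bigr|\le Q^{-\ell/5}.
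\]
\end{lemma}

\begin{proof}
Let $\xi^*$ be the sparse solution from Lemma~\ref{lem:system}. Let $J$ be its support, and let $\cE^*$ be the set of equations that mention an unknown in $J$. Then $e_0\in\cE^*$ and $|J|,|\cE^*|=O(\log\ell)$.

Condition on all $X_v,Y_v$ with $v\notin J$, and on all encodings for equations outside $\cE^*$. We prove the bound for each such conditioning. From now on, expectations are over uniform and independent choices of the remaining parts of $x$ and $y$. The conditional law of $\mathcal{D}_{a,b}$ is this product distribution conditioned on the event
\[
G=\{\xi=0\text{ and }\zeta_e=0\text{ for all }e\in\cE^*\setminus\{e_0\}\}.
\]
By Lemma~\ref{lem:exact}, $\Pr[G]\ge Q^{-|J|-11|\cE^*|}=Q^{-O(\log\ell)}$. For $\xi'\in\{0,\xi^*\}$, put
\[
I(\xi')=\E\Bigl[p(x)p'(y)\,\one[\xi=\xi']\prod_{e\in\cE^*}\kappa(\zeta_e)\Bigr].
\]

\emph{Replacing $\kappa$ by an indicator.}
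Suppose that $\xi'$ satisfies $e$. We claim that replacing the factor $\kappa(\zeta_e)$ by $\one[\zeta_e=0]$ changes the expectation by at most $Q^{-\ell/4}$, even if other factors have already been replaced. On the event $\xi=\xi'$ we have $\pi(\zeta_e)=0$. By~\eqref{eq:kernel}, it suffices to bound the contribution of one non-degenerate $\lambda$. Fix everything except the two pads of $e$. Up to an additive constant, $\lambda(\zeta_e)$ is a bilinear form in these pads of rank $\ell\dim\cP\ge\ell k/2$. Among the other factors, only $p$ and $p'$ depend on these pads. So~\eqref{eq:lindsey} proves the claim.

Making this replacement for all $e\ne e_0$ when $\xi'=0$, and for all $e$ when $\xi'=\xi^*$, gives
\[
\bigl|I(0)-\E[pp'\one_G\kappa_0]\bigr|\le|\cE^*|Q^{-\ell/4}
\qquad\text{and}\qquad
|I(\xi^*)|\le|\cE^*|Q^{-\ell/4}.
\]
The second bound uses that, after all replacements, only compatible pairs contribute.

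\emph{Changing the hidden assignment.}
We claim that $|I(0)-I(\xi^*)|\le2Q^{-\ell/2}$. The product of the factors $\kappa(\zeta_e)$ is a combination of terms $\prod_e\chi(\lambda_e(\zeta_e))$ with $\lambda_e\in\Lambda$, whose coefficients are nonnegative and have sum at most $1$. Consider one term, and condition on the $\lambda_e$-sketches for all $e\in\cE^*$. The term becomes a constant sign, the two inputs stay independent, and the vectors $X_v,Y_v$ with $v\in J$ stay uniform.

The function $\one[\xi=0]-\one[\xi=\xi^*]$ is a combination of nontrivial characters of $(\xi_v)_{v\in J}$, with coefficients of total absolute value at most $2$. Each character is $\chi$ applied to a bilinear form in $X$ and $Y$ of rank at least $\ell k$. After averaging $p$ and $p'$ over the encodings, \eqref{eq:lindsey} proves the claim.

Altogether, $|\E[pp'\one_G\kappa_0]|\le(2|\cE^*|+2)Q^{-\ell/4}$. Dividing by $\Pr[G]$ proves the lemma, as $\ell$ is large.
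\end{proof}

\subsection{Main Lemma}

\begin{definition}
Let $\theta=Q^{-\ell/50}$. A monotone function $g$ is \emph{critical} for a word $a$ if there are $U\subseteq\cX_a$ and $V\subseteq\cY_a$ such that $g(u(x))=1$ for all $x\in U$, $g(v(y))=0$ for all $y\in V$, and
\[
\E_{\mathcal{D}_{a,a}}\bigl[\one_U(x)\one_V(y)\kappa_0\bigr]\ge\theta .
\]
\end{definition}

\begin{lemma}\label{lem:leaves}
Suppose $h_b$ is computed by a monotone formula whose leaves are labelled by monotone functions, none of them critical for $b$. Then the formula has at least $Q^{\ell/50-10}$ leaves.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:kw} partitions $\cX_b\times\cY_b$ into one rectangle per leaf. Each has signed measure less than $\theta$, and by~\eqref{eq:mass} the total is at least $Q^{-10}$.
\end{proof}

\begin{lemma}[Main lemma]\label{lem:main}
If $\varphi$ is unsatisfiable, then every monotone function is critical for at most a $Q^{-\ell}$ fraction of the words.
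\end{lemma}

\begin{proof}
Let $T$ be the set of words for which $g$ is critical, and choose witnesses $U_a,V_a$ for each $a\in T$. For $b\in T$, $y\in\cY_b$ and any input $x$ of Alice, define
\[
\phi_b(x,y)=\E_{y'}\bigl[\one_{V_b}(y')\,\kappa_0(x,y')\bigr],
\]
where $y'$ is obtained from $y$ by resampling its encoding for $e_0$. This function has values in $[-1,1]$. It depends on $x$ only through $x_{e_0}$, and it does not depend on $y_{e_0}$. For $a,b\in T$, let
\[
\Psi(a,b)=\E_{\mathcal{D}_{a,b}}\bigl[\one_{U_a}(x)\,\phi_b(x,y)^2\bigr].
\]

\emph{Equal words.}
Resampling $y_{e_0}$ preserves $\mathcal{D}_{a,a}$, so $\E[\one_{U_a}\phi_a]\ge\theta$. By Cauchy--Schwarz, $\Psi(a,a)\ge\theta^2$.

\emph{Adjacent words.}
Let $a\sim b$. Expanding one copy of $\phi_b$ gives
\[
\Psi(a,b)=\E_{\mathcal{D}_{a,b}}\bigl[\one_{U_a}(x)\one_{V_b}(y)\,\phi_b(x,y)\,\kappa_0\bigr].
\]
In the other copy, expand $\kappa_0$ over $\lambda\in\Lambda$ and condition on the $\lambda$-sketch $\sigma$ of $y'_{e_0}$. The law of $\sigma$ does not depend on $y$, so
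\[
\phi_b(x,y)=Q^{-10}\sum_{\lambda\in\Lambda}\E_\sigma\Bigl[c_{\lambda,\sigma}(x)\cdot\Pr[y'\in V_b\mid y,\sigma]\Bigr]
\]
for some signs $c_{\lambda,\sigma}(x)$. This writes $\phi_b$ as a combination, of total weight at most $1$, of products of a bounded function of $x$ and a bounded function of $y$. Since $g$ is monotone, $U_a\times V_b$ has no compatible pair. Lemma~\ref{lem:switch}, applied to each product times $\one_{U_a}\one_{V_b}$, gives $\Psi(a,b)\le Q^{-\ell/5}$.

\emph{Extracting a sparse set of words.}
Since $x_{e_0}$ is part of $Z$, Lemma~\ref{lem:common} gives
\[
\Psi(a,b)=\E_Z\bigl[P_a(Z)P'_b(Z)\bigr],
\]
where $P_a=\E[\one_{U_a}\mid Z]$ and $P'_b=\E[\phi_b^2\mid Z]$ have values in $[0,1]$, and the law of $Z$ is the same for all $a,b$. Put $\tau=\theta^2/2$ and
\[
T_Z=\{a\in T:P_a(Z)P'_a(Z)\ge\tau\}.
\]
The bound for equal words shows that each $a\in T$ lies in $T_Z$ with probability at least $\tau$. If $a,b\in T_Z$, then $P_a(Z)P'_b(Z)\ge\tau^2$. So each adjacent pair lies in $T_Z$ with probability at most $Q^{-\ell/5}/\tau^2$.

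Let $e(T_Z)$ count the adjacent ordered pairs in $T_Z$. By Lemma~\ref{lem:words}, $|T_Z|^2\le Q\,e(T_Z)+\epsilon^2|\Omega|^2$ for every $Z$. Taking expectations,
\[
\tau^2|T|^2\le Q^{1-\ell/5}\tau^{-2}|T|^2+\epsilon^2|\Omega|^2 .
\]
Since $\tau^4=Q^{-4\ell/25}/16$, the first term on the right is at most half of the left side. Hence $|T|/|\Omega|\le2\epsilon/\tau=Q^{O(\ell)-\Omega(\ell^2)}\le Q^{-\ell}$.
\end{proof}

\section{Hardness of Approximation}

\subsection{Formula Size}

\begin{theorem}\label{thm:main}
There are a constant $\delta>0$ and a randomised quasipolynomial-time algorithm with the following behaviour. Given a 3-CNF formula $\varphi$ of sufficiently large size $m$, it outputs the truth table of a monotone function $f:\{0,1\}^n\to\{0,1\}$, where $n\le\polylog(m)$, and a number $s=2^{\Theta(n)}$.
\begin{enumerate}
\item If $\varphi$ is satisfiable, then always $\mD(f)\le\log s$, and hence $\mL(f)\le s$.
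\item If $\varphi$ is unsatisfiable, then $\mL(f)>2^{\delta n}s$ with probability at least $0.99$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $M=Q^{c_1\ell^2}$, where the integer $c_1$ is large enough that Lemma~\ref{lem:upper} gives $\mD(F_A)\le\log M$. Choose independent uniformly random tables $r_d:\{0,1\}^{\log M}\to\Omega_d$ for $d\in[D]$. For $w=(w_1,\dots,w_D)$, let $r(w)=(r_1(w_1),\dots,r_D(w_D))$. With a second string $\bar w$ of the same length as $w$, define
\[
f(w,\bar w,u)=
\begin{cases}
0&\text{if $w$ and $\bar w$ are both $0$ in some position,}\\
h_{r(w)}(u)&\text{if $\bar w$ is the complement of $w$,}\\
1&\text{otherwise.}
\end{cases}
\]
This function is monotone and has $n=\Theta_\ell(k)$ variables. Its truth table can be computed by exhaustive search in time $2^{\polylog(m)}$.

\emph{The satisfiable case.}
For the rectangles of Lemma~\ref{lem:words}, the identity
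\[
h_{r(w)}(u)=\bigvee_{A\times A'}\Bigl(F_A(u)\wedge\bigwedge_{d\le D}[r_d(w_d)\in A'_d]\Bigr)
\]
holds for all $w$ and $u$. Each condition on $w_d$ has a DNF with at most $M$ terms, in which we use $\bar w$ for the negated literals. Call the resulting monotone formula $H$. With $i$ ranging over bit positions,
\[
f=\bigwedge_i\bigl(w[i]\vee\bar w[i]\bigr)\wedge\Bigl(H\vee\bigvee_i\bigl(w[i]\wedge\bar w[i]\bigr)\Bigr).
\]
There are $Q^{O(1)}$ rectangles. So $\mD(f)\le\log s$ for $s=MQ^{c_2}$, where the constant $c_2$ does not depend on $\ell$.

\emph{The unsatisfiable case.}
Fix a monotone function $g$ of all $n$ variables. Let $g_w$ be its restriction to $w$ and to the complementary $\bar w$. Let $C_g(w)$ be the set of words for which $g_w$ is critical. This set does not depend on the tables, and by Lemma~\ref{lem:main} its density is at most $Q^{-\ell}$. Put
\[
\rho_g=\Pr_w[r(w)\in C_g(w)].
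\]
We bound a high moment of $\rho_g$ over the choice of the tables, as in~\cite{IK10}. Let $p=M/Q$. Then $\E_r[\rho_g^p]$ is the probability that $r(w^i)\in C_g(w^i)$ for each of $p$ independent uniform strings $w^1,\dots,w^p$.

Reveal these strings in order, together with the table entries that they read. If $w^i$ reads $z$ entries that were read before, its other entries are uniform, so it succeeds with probability at most $Q^zQ^{-\ell}$. The $D$ parts of $w^i$ repeat earlier ones independently, each with probability at most $p/M$. Hence $\E[Q^z]\le(1+Qp/M)^D=2^D$, and so $\E_r[\rho_g^p]\le(2^DQ^{-\ell})^p$. By Markov's inequality,
\[
\Pr_r\bigl[\rho_g>2^{D+1}Q^{-\ell}\bigr]\le2^{-M/Q}.
\]
Let $s_0=M/Q^2$. There are $n^{O(s_0)}\le2^{M/Q}/100$ monotone functions $g$ with $\mL(g)\le s_0$. So with probability at least $0.99$, all of them have $\rho_g\le2^{D+1}Q^{-\ell}$. Fix such tables.

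Apply Lemma~\ref{lem:cut} to $f$ and $s_0$. Suppose that the resulting formula had fewer than $Q^{\ell/50-10}$ leaves. By a union bound, there would be a string $w$ such that no leaf function $g$ has $g_w$ critical for $r(w)$. Restricting the formula to this $w$ would contradict Lemma~\ref{lem:leaves}. Therefore $1+\mL(f)/s_0=\Omega(Q^{\ell/50-10})$, and
\[
\mL(f)\ge MQ^{\ell/50-13}>Qs
\]
for large $\ell$. Since $\ell$ is a constant and $n=O_\ell(k)$, we have $Q\ge2^{\delta n}$ for a constant $\delta>0$.
\end{proof}

\subsection{Depth and Learning}

\begin{corollary}\label{cor:main}
There are constants $\delta,\eta,\gamma>0$ for which the following holds. Consider these tasks for monotone functions $f$ on $n$ variables, where $N=2^n$.
\begin{enumerate}
\item Given the truth table, output a number between $\mL(f)$ and $N^\delta\mL(f)$.
\item Given the truth table, output a number between $\mD(f)$ and $\mD(f)+\delta n$.
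\item Given $s=2^{\Theta(n)}$, $\varepsilon=1/(2N)$ and membership queries to $f$ with $\mL(f)\le s$, output a monotone formula of size at most $s^{1+\eta}$ that has error at most $\varepsilon$ under the uniform distribution.
\end{enumerate}
None of these tasks can be solved in randomised time $2^{\polylog(N)}$, unless every problem in $\NP$ has a bounded-error randomised quasipolynomial-time algorithm. Under rETH, none can be solved in time $2^{2^{n^\gamma}}$.
\end{corollary}

\begin{proof}
Each of the first two tasks distinguishes the two cases of Theorem~\ref{thm:main}, the second because $\mD(f)\ge\log\mL(f)$. For the third, choose $\eta$ so that $s^\eta\le2^{\delta n}$. Run the learner within its time bound, answering queries from the truth table. Accept if it returns a monotone formula for $f$ of size at most $s^{1+\eta}$. An error of at most $\varepsilon$ means exact agreement, so this also distinguishes the two cases. Both time bounds follow from $n\le\polylog(m)$.
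\end{proof}

\appendix
\normalsize

\section{Construction of the Succinct Graphs}\label{app:graphs}

We prove Theorem~\ref{thm:graphs}. The route is familiar from the hardness of colouring, but we have to control how much of the adjacency relation depends on $\varphi$. We use the following known results.
\begin{itemize}
\item \emph{The PCP theorem}~\cite{Din07}. In polynomial time, $\varphi$ can be turned into a binary constraint graph on $2^d$ vertices, where $d=O(\log m)$, with no loops and with constant degree and alphabet. It is satisfiable if $\varphi$ is. Otherwise every assignment violates $\Omega(2^d)$ constraints.
\item \emph{Bene\v{s} routing}~\cite{Lei92}. Any permutation of $\{0,1\}^d$ can be routed, in time $2^{O(d)}$, along hypercube paths so that each vertex lies on $O(d)$ paths.
\item \emph{Parallel repetition}~\cite{Raz98,Hol09}. If a two-prover game with $a$-bit answers has value at most $1-\gamma$, then its $r$-fold repetition has value at most $\exp(-\Omega(\gamma^3r/a))$.
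\item \emph{PCPs of proximity}~\cite{BGHSV06,Din07}. A circuit can be turned in polynomial time into a 3-CNF in its inputs and auxiliary variables. Accepted inputs extend to satisfying assignments. If an input is $\gamma$-far from all accepted ones, every extension violates an $\Omega(\gamma)$ fraction of the clauses. By splitting each clause with a fresh variable, we may assume that every clause contains an auxiliary variable.
\item \emph{Expander walks}~\cite{HLW06}. For even $\sigma$ and constant $\lambda>0$, there is a graph on $\{0,1\}^\sigma$, regular of degree $\poly(1/\lambda)$, whose neighbour function is computable in time $\poly(\sigma)$, with the following property. For any sets $I_1,\dots,I_p$ of density at most $\rho$, a random walk has its $i$th vertex in $I_i$ for every $i$ with probability at most $(\rho+\lambda)^{p-1}$.
\end{itemize}

\subsection{A Projection Game with a Succinct Graph}

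A \emph{projection game} is a distribution on the edges of a bipartite multigraph between \emph{centres} and \emph{outer vertices}. Each edge $e$ carries a map $\pi_e$ from outer labels to centre labels. The value is the maximum, over labellings, of the probability that $\pi_e$ maps the label of one end of $e$ to the label of the other.

The next lemma combines routing onto a structured graph, as in~\cite{DM11}, with the use of a graph that is independent of the instance, as in~\cite{FJ12}.

\begin{lemma}\label{lem:game}
For every $\gamma>0$, one can construct from $\varphi$ in quasipolynomial time a projection game with alphabets of constant size such that:
\begin{enumerate}
\item Its value is $1$ if $\varphi$ is satisfiable, and at most $\gamma$ otherwise.
\item Each map $\pi_e$ is described by $O(1+\log(1/\gamma))$ bits.
\item Randomised circuits of size $\polylog(m)$ sample a centre from its marginal distribution and, given a centre, an incident edge and its outer vertex from the conditional distribution. Their outputs are always valid, and their statistical error is at most $1/m$.
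\end{enumerate}
\end{lemma}

\begin{proof}
Start with the constraint graph from the PCP theorem. Split its edges into $O(1)$ matchings, and route each constraint along a simple hypercube path between its ends. A hypercube vertex now receives a label of $O(d)$ bits: its own value, and one value for each path through it. A hypercube edge checks that the paths using it carry equal values at both ends. It also checks that a path starting at one of its ends carries the value of that vertex, and that a path finishing at one of its ends satisfies the original constraint.

Each violated original constraint causes a violated edge on its path. So, viewed as a game between the even and the odd vertices, the hypercube has value $1$ or at most $1-\Omega(1/d^2)$. Repeat this game $\poly(d)$ times, to get value $1$ or at most $1/2$. Vertex names, labels and descriptions of constraints have $\poly(d)$ bits, and a uniform edge at a given vertex is easy to sample.

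Fix an explicit linear code of constant relative distance. Let $C$ be the circuit of size $\poly(d)$ that accepts three codewords of equal length when they encode two labels and the description of a constraint that these labels satisfy. Let $\psi$ be a PCP of proximity for $C$. Give each vertex of the repeated game a block of bits. Give each edge a copy of $\psi$ that reads the blocks at its ends, has its own auxiliary variables, and has the encoded description of its constraint substituted for the third block.

The resulting clauses can all be satisfied if $\varphi$ is satisfiable. Otherwise, decode each block to a nearest codeword. At least half of the edges are violated by the decoded labels, and for each such edge the three blocks are $\Omega(1)$-far from every input accepted by $C$. So a constant fraction of the clauses is violated.

Now form the clause--variable game. It picks an edge, a clause of $\psi$ and a position in that clause, all uniformly. The centre is the variable in that position. A substituted position is treated as a variable private to the edge, which the clause ignores. Every clause contains an auxiliary variable and so is satisfiable, and we let the eight outer labels stand for its satisfying assignments, with repetitions. This game has value $1$ or $1-\Omega(1)$.

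Only the projections depend on the substituted constants. Given a centre, an incident edge of the game is sampled in two steps. First choose an edge of the repeated game, which is either determined by the centre or uniform at a known vertex. Then choose a uniform occurrence in $\psi$ of the corresponding variable. Circuits of size $\polylog(m)$ do this with error at most $1/m^2$. A further $O(1+\log(1/\gamma))$ parallel repetitions prove the lemma.
\end{proof}

\subsection{The Graph on Seeds}

We use a variant of the tests of Samorodnitsky and Trevisan~\cite{ST00} and of H{\aa}stad and Khot~\cite{HK05}, and analyse it by the method of H{\aa}stad and Wigderson~\cite{HW03}.

Apply Lemma~\ref{lem:game} with $\gamma=2^{-2t^3}$. Choose a centre and $t$ independent incident edges, with outer vertices $v_p$ and projections $\pi_p$ for $p\in[t]$. For $i,j\in\mathbb{Z}_t$, choose uniform $\F_2$-valued functions $f_{ij}$ on the centre alphabet, and $g_{pi},g'_{pi},g''_{pi}$ on the outer alphabet. \emph{Query} $(p,i,j)$ is the pair
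\[
\bigl(v_p,\ f_{ij}\circ\pi_p+g_{pi}+g'_{pj}\,g''_{p,i+j}\bigr).
\]
These choices are sampled from a \emph{seed} in $\{0,1\}^\sigma$, where $\sigma$ is even and $\log m\le\sigma\le\polylog(m)$, with statistical error at most $2^{-t^3}$. In the graph $G_0$, two seeds are adjacent if, for some $(p,i,j)$, their queries have the same vertex and complementary functions.

\begin{lemma}\label{lem:seeds}
If $\varphi$ is satisfiable, $G_0$ has a proper colouring with $2^{4t^2}$ colours. Otherwise, its independent sets have density at most $3\cdot2^{-t^3}$.
\end{lemma}

\begin{proof}
Given a labelling of value $1$, colour a seed by the values of its $4t^2$ functions at the labels of their vertices. The colour determines the value of each queried function at the label of $v_p$. So the colouring is proper.

Now let $\varphi$ be unsatisfiable and let $I$ be an independent set. For each index $(p,i,j)$ and each outer vertex, the functions queried there by seeds in $I$ include no complementary pair. So there is a $\pm1$-valued table $A$ on functions that is $1$ on all of them and satisfies $A(g+1)=-A(g)$. For seeds in $I$, all $t^3$ queries receive the answer $1$. Expand the indicator of this event as $\prod(1+A)/2$. It then suffices to show that, under the exact distribution, the product of any nonempty set of answers has expectation at most $\sqrt\gamma=2^{-t^3}$ in absolute value.

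Pick a query $(p,i,j)$ in the set, and write $f,g,g',g''$ for its four functions and $A$ for its table. Fix all other random choices. The answers with first index different from $p$ multiply to a function $F(f)$, which does not depend on the $p$th edge. Any other query with first index $p$ avoids $f$ and involves at most one of $g,g',g''$. So for some $\pm1$-valued $H,H',H''$, the conditional expectation is
\begin{align*}
&\E\bigl[F(f)H(g)H'(g')H''(g'')\,A(f\circ\pi_p+g+g'g'')\bigr]\\
&\qquad=\sum_T\hat A(T)\,\hat H(T)\,\hat F(T^*)\,\E\bigl[H'(g')H''(g'')(-1)^{\sum_{z\in T}g'(z)g''(z)}\bigr].
\end{align*}
Here $T$ ranges over sets of outer labels, and $T^*$ is the set of centre labels with an odd number of preimages in $T$. The last expectation is at most $2^{-|T|/2}$ in absolute value by Lindsey's lemma. Also, $\hat A(T)=0$ unless $|T|$ is odd, and in that case $T^*$ is nonempty. By Cauchy--Schwarz, the square of the overall expectation is at most
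\[
\E\sum_{|T|\text{ odd}}\hat A(T)^2\,\hat F(T^*)^2/|T| .
\]
This is a lower bound on the success probability of the following randomised labelling. An outer vertex picks $T$ with probability $\hat A(T)^2$ and takes a uniform element of it. A centre samples the choices that determine $F$, picks a set $T'$ with probability $\hat F(T')^2$, and takes any element of it if there is one. Hence the displayed quantity is at most $\gamma$.
\end{proof}

\subsection{Two Graph Products}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
We first take a derandomised product, as in~\cite{AFWZ95}. The vertices of $G_1$ are the walks with $\sigma$ vertices in an expander on the seeds with $\lambda=2^{-t^3}$. Two walks are adjacent if, for some $i$, their $i$th seeds are adjacent in $G_0$.

Name a walk by its first seed, its steps, and the descriptions of the $t$ projections used by each of its seeds. After padding, names have $B_1=\Theta(t^4\sigma)$ bits, with absolute constants. All queries along a walk can be computed from its name, so adjacency has a circuit of size $\polylog(m)$.

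If $\varphi$ is satisfiable, colouring each seed separately gives a proper colouring of $G_1$ with $2^{4t^2\sigma}$ colours. Suppose it is not. The $i$th seeds of an independent set of walks form an independent set of $G_0$. So independent sets of $G_1$ have density at most $(4\cdot2^{-t^3})^{\sigma-1}=2^{-\Omega(t^3\sigma)}$.

To cover the non-adjacent pairs exactly, we take a lexicographic power, as in~\cite{CHHK14}. Let $\Gamma$ be the set of $t^2$-tuples of names, so that $B=t^2B_1$. Two distinct tuples are adjacent if their entries at the first position where they differ are adjacent in $G_1$. This relation also has a circuit of size $\polylog(m)$.

The first entries of an independent set of tuples are independent in $G_1$, and the tuples with a given first entry are independent in the next lower power. By induction, in the unsatisfiable case independent sets have density $2^{-\Omega(t^5\sigma)}=2^{-\Omega(B/t)}$.

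In the satisfiable case, choose a position $i$, a colour for each earlier position, and an ordered pair of distinct non-adjacent vertices of $G_1$. Take the rectangle of all pairs of tuples that both have these colours before position $i$ and have this pair of entries at position $i$. Add the rectangles in which both tuples have the same prescribed colour at every position. In each of these rectangles, the first differing entries, if any, have the same colour or are the chosen pair. So the rectangle contains only non-adjacent pairs. Every non-adjacent pair is covered. The number of rectangles is at most
\[
(t^22^{2B_1}+1)\,2^{4t^4\sigma}=2^{O(B_1)}=2^{O(B/t^2)}.\qedhere
\]
\end{proof}

\section{Construction of the Local Checks}\label{app:codes}

We prove Lemma~\ref{lem:codes}. The first two properties are the usual multiplication property of algebraic-geometry codes~\cite{CC88,CC06}. The third is a version of the error-locator argument~\cite{Pel92}.

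Recall that $2\cdot64^i\le k\le4\cdot64^i$. The tower of Garcia and Stichtenoth~\cite{GS96} contains a function field over $\F=\F_{64^2}$ of genus $g\le64^i\le k/2$ with at least $63\cdot64^i>11k$ rational places. It has a place $P$ of degree $k$, because $2g+1\le q^{(k-1)/2}(q^{1/2}-1)$~\cite[Corollary~5.2.10]{Sti09}.

Fix a rational place $\infty$. Let $\cO$ be the Dedekind ring of functions with no other pole, and let $\cO_r$ be the space of those with pole order at most $r$. We regard $P$ as a prime ideal, with $\cO/P=\K$. The degree of a nonzero ideal $I$ is $\dim_\F\cO/I$. By the Riemann--Roch theorem, $\dim\cO_r\ge r+1-g$, and the map $\cO_r\to\cO/I$ is onto whenever $r\ge\deg I+2g-1$.

Evaluation at $\nu=11k$ other rational places is injective on $\cO_{11k-1}$ and respects products. We identify this space with its image in $\F^\nu$. Let $\pi$ be reduction modulo $P$ on this image, extended linearly to $\F^\nu$, and put
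\[
\cN=\cO_{3k},\qquad\cW=\cO_{6k},\qquad\cH=\cO_{9k},\qquad\cP=\cO_{2k-1}\cap P .
\]
All products in the first two properties lie in $\cO_{11k-1}$. Moreover, $\cN$ maps onto $\cO/P$, and $\dim\cP\ge k-g\ge k/2$. So these two properties hold.

For the third, suppose that $\lambda(x\cH)=0$ for a nonzero $x\in\cP$. The ideal $x\cO$ has degree at most $2k-1$. Hence $x\cO=PI$ for an ideal $I$ of degree less than $k$, which is therefore coprime to $P$. We have $\cO_{9k}\cap x\cO\subseteq x\cH$. So the restriction of $\lambda$ to $\cO_{9k}$ factors through
\[
\cO/x\cO\cong\cO/P\times\cO/I .
\]
Thus there is a linear map $\mu:\K\to\F$ such that $\lambda'=\lambda-\mu\circ\pi$ vanishes on $\cO_{9k}\cap I$.

Take $\cW'=\cW\cap I$ and $\cN'=\cN\cap I$. Both $\cW'\cN$ and $\cW\cN'$ lie in $\cO_{9k}\cap I$, so $\lambda'$ vanishes on them. Since $3k\ge\deg(PI)+2g-1$, the space $\cN$ maps onto $\cO/P\times\cO/I$. Hence $\pi(\cN')=\K$, and also $\pi(\cW')=\K$ because $\cN'\subseteq\cW'$. So $\lambda'$ is blind.\hfill$\square$

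\end{document}
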